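# The dimension of the boundary of quasi-Fuchsian punctured torus space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the boundaries of the Maskit slice, of all Bers slices and of all $\lambda$–slices of quasi-Fuchsian punctured torus space have one and the same Hausdorff dimension $\delta$, and that $1<\delta<2$. The boundary of the whole space has dimension $2+\delta$. We express $\delta$ in terms of trace polynomials. We also show that the Maskit and Bers boundaries spiral at almost every point.

## 0 Introduction

In this paper we determine the size of the boundary of quasi-Fuchsian punctured torus space. By a *punctured torus group* we mean a discrete subgroup of $\mathrm{PSL}(2,\mathbb C)$, freely generated by a marked pair $S,T$ with parabolic commutator. Up to conjugacy, the quasi-Fuchsian groups among these form an open subset $\mathcal Q$ of a complex surface, and the others make up its boundary.

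One usually looks at $\mathcal Q$ through one-dimensional slices. In a *Bers slice* one of the two Riemann surfaces at infinity is fixed. In the *Maskit slice* $\mathcal M$ that surface is pinched along $S$. In the *$\lambda$–slices* $\mathcal Q_\lambda$ of Parker and Parkkonen [20], the first of the complex Fenchel–Nielsen coordinates $(\lambda,\tau)$ is real and fixed. In computer pictures [9, 20, 24] these slices have fractal boundaries which look much alike under magnification.

Our main result is that there is a single number $\delta$, with
$$1<\delta<2,$$
which is the Hausdorff dimension of every non-empty open piece of the boundary of every one of these slices (Theorems 4.1 and 5.1). Every non-empty open piece of $\partial\mathcal Q$ has dimension $2+\delta$ (Theorem 5.2). Let $T_{p/q}$ be the trace polynomial of the curve $p/q$ on the Maskit slice and let $\mu_{p/q}$ be the cusp at which this curve is pinched. Then $\delta$ is the exponent of convergence of
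$$\sum_{0<p/q\le1}\bigl|T'_{p/q}(\mu_{p/q})\bigr|^{-s}.\tag{0.1}$$
We also prove that the Maskit and Bers boundaries spiral infinitely in both directions about almost every point, in the sense of harmonic measure (Theorem 4.4).

Minsky [17] proved that the Maskit and Bers boundaries are Jordan curves. Miyachi [18] showed that they have cusps, so they are not quasicircles, and Goodman [7] found an uncountable dense set of points where they spiral. Bromberg [4] showed that $\overline{\mathcal Q}$ is not locally connected. We know of no earlier determination of the Hausdorff dimension of any of these boundaries. Our result contrasts with Shishikura's theorem [22] that the boundary of the Mandelbrot set has dimension $2$.

We treat change of marking as a renormalisation operator, as McMullen did at pseudo-Anosov fixed points [16]. The principle that hyperbolicity of renormalisation forces universality is familiar from quadratic dynamics [13]. Here we need hyperbolicity along all continued fractions, with constants independent of the partial quotients. We obtain it from an indefinite Hermitian form which increases across each tetrahedron of a layered triangulation. This is an infinitesimal version of the positivity of Neumann and Zagier [19], used as in Wojtkowski's cone criterion [23]. The passage from distortion estimates to dimension follows Bowen [3] and Mauldin–Urbański [15].

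## 1 Traces and slices

In this section we fix notation and state the results on Kleinian groups that we use.

Let $\mathcal X$ be the variety of $\mathrm{PSL}(2,\mathbb C)$ characters of $\langle S,T\rangle$ with commutator trace $-2$. We label simple closed curves by the vertices of the Farey tessellation of the upper half plane $\mathbb H$, so that $S$ has label $\infty$ and $S^{-n}T$ has label $n$. Choose a lift to $\mathrm{SL}(2,\mathbb C)$. If $x,y$ are the traces at the ends of a Farey edge and $z,z'$ those at the two adjacent vertices, then
$$z+z'=xy,\qquad zz'=x^2+y^2.\tag{1.1}$$
With $x=\operatorname{tr}S$ and $Y_n=\operatorname{tr}(S^{-n}T)/x$ this gives
$$Y_{n+1}+Y_{n-1}=xY_n,\qquad Y_{n+1}Y_{n-1}=1+Y_n^2,\qquad 1+Y_n^2+Y_{n+1}^2=xY_nY_{n+1}.\tag{1.2}$$
Thus $\log Y_0$ and $\log Y_1$ are local coordinates near any punctured torus group. For a tangent vector $\xi$ we put
$$u_n=d\log Y_n(\xi),\qquad |\xi|^2=|u_0|^2+|u_1|^2,\qquad H(\xi)=\operatorname{Im}(u_0\bar u_1).$$
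Distances in $\mathcal X$ refer to this norm. We write $\widehat{\mathbb R}=\mathbb R\cup\{\infty\}$ and $\overline{\mathbb H}=\mathbb H\cup\widehat{\mathbb R}$.

**Theorem 1.1** (Minsky [17, Theorems B and 4.1]). *Bers' parametrisation $\rho\colon\mathbb H\times\mathbb H\to\mathcal Q$ extends to a continuous bijection from $\overline{\mathbb H}\times\overline{\mathbb H}\setminus\{(t,t):t\in\widehat{\mathbb R}\}$ onto the space of punctured torus groups. If $S$ is loxodromic and sufficiently short in $\rho(\nu,\sigma)$, with complex length $\ell$, then $2\pi i/\ell$ lies within a universal hyperbolic distance of $\nu-\bar\sigma+i$.*

The map $\rho(\nu,\sigma)$ is holomorphic in $\nu$ and antiholomorphic in $\sigma$. Interchanging $\nu$ and $\sigma$ conjugates all traces. The map is equivariant for $\mathrm{PGL}(2,\mathbb Z)$, provided that an orientation reversing element acts on $\mathcal X$ by change of marking followed by complex conjugation.

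For the Maskit slice [9, 20], let $f(\mu)$ be the character with
$$x=2,\qquad Y_n=-i(\mu-2n)/2.\tag{1.3}$$
Then $\rho(\nu,\infty)=f(\Phi(\nu))$, where $\Phi$ maps $\mathbb H$ conformally onto $\mathcal M$. This map is continuous and injective on $\mathbb H\cup\mathbb R$, where it satisfies $\operatorname{Im}\Phi>0$ and $\Phi(\nu+1)=\Phi(\nu)+2$. Also $\rho(\infty,\sigma)=f(\overline{\Phi(\sigma)})$. A direct calculation gives
$$H(f'(\mu))=\frac{2\operatorname{Im}\mu}{|\mu|^2|\mu-2|^2}.\tag{1.4}$$
So $H$ is positive on the direction $dx=0$ at $\rho(\nu,\infty)$, and negative on it at $\rho(\infty,\sigma)$.

For the Bers slices, consider the projective structures with a cusp on the surface $\sigma\in\mathbb H$. They form a complex line, and we choose a coordinate $z$ on these lines holomorphically in $\bar\sigma$. The holonomy $(\bar\sigma,z)\mapsto f_\sigma(z)\in\mathcal X$ is a local biholomorphism [12] and is injective on each line [10]. The Bers embedding $\Phi_\sigma$ satisfies $f_\sigma(\Phi_\sigma(\nu))=\rho(\nu,\sigma)$. It is antiholomorphic in $\sigma$ and locally uniformly bounded. By Theorem 1.1 it extends to a continuous function on $\overline{\mathbb H}\times\mathbb H$, injective in $\nu$.

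In both cases we have a triple $(f,\Phi,\sigma)$ with $f\circ\Phi=\rho(\cdot,\sigma)$. We use the word *slice* for such a triple and also for its image $(g\circ f,\Phi\circ g^{-1},g\sigma)$ under $g\in\mathrm{PGL}(2,\mathbb Z)$. Some of these maps are antiholomorphic, which affects none of our estimates.

**Lemma 1.2.** *Let $t,t'$ be distinct points of $\widehat{\mathbb R}$ with $-\infty\le t'\le n\le t\le\infty$. Then $\operatorname{Im}Y_n^2\le0$ at $\rho(t,t')$.*

*Proof.* Suppose first that $t,t'$ are the fixed points of a hyperbolic element of $\mathrm{SL}(2,\mathbb Z)$. Then $\rho(t,t')$ is the fibre group of a punctured torus bundle. Its layered triangulation has one tetrahedron for each Farey edge separating $t'$ from $t$. By a theorem going back to Jørgensen, and proved in [11] and [8], these tetrahedra straighten to non-degenerate, positively oriented ideal tetrahedra.

The tetrahedron of the edge $(n,\infty)$ has cross-ratio $-Y_n^2$, for an ordering of its vertices fixed by the combinatorics [1, Chapter 2]. Hence $\operatorname{Im}Y_n^2$ has the same sign for all such pairs. These pairs are dense, so a weak inequality holds in general. Letting $n\to-\infty$ in (1.3) identifies the sign. ∎

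## 2 Renormalisation

We now show that change of marking along a continued fraction is uniformly hyperbolic.

Put $I=[1,\infty]$ and $I'=[-1,0]$. For an integer $N$ let $\gamma_N(\nu)=1/(\bar\nu-N)$, and let $R_N$ be the corresponding map of $\mathcal X$. It sends $(Y_0,Y_1)$ to the complex conjugate of $(1/Y_N,\,Y_{N+1}/Y_N)$. For $N\ge1$ the map $\gamma_N$ sends $[N,N+1]$ onto $I$ and $I'$ into itself. We set
$$A_N=\rho([N,N+1]\times I').$$
Both $A_N$ and $R_NA_N$ lie in the compact set $A=\rho(I\times I')$.

A *word* is a finite sequence $\omega=(N_1,\dots,N_k)$ of positive integers. We write
$$\gamma_\omega=\gamma_{N_k}\circ\dots\circ\gamma_{N_1},\qquad I_\omega=\gamma_\omega^{-1}(I),\qquad t_\omega=\gamma_\omega^{-1}(\infty),$$
and define $R_\omega$ likewise. Thus $I_\omega$ consists of the numbers with a continued fraction beginning with $\omega$. Let $J_\omega(p)$ be the norm of the derivative of $R_\omega$ at $p$.

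Differentiating (1.2) gives $u_{n+1}+u_{n-1}=2Y_n^2u_n/(1+Y_n^2)$, and $DR_N$ sends $(u_0,u_1)$ to $(-\bar u_N,\bar u_{N+1}-\bar u_N)$. It follows that $R_N$ preserves $|\det(\xi,\zeta)|$ for pairs of tangent vectors, and that for $N\ge0$
$$H(DR_N\xi)-H(\xi)=-2\sum_{n=1}^N\frac{\operatorname{Im}Y_n^2}{|1+Y_n^2|^2}\,|u_n|^2.\tag{2.1}$$
By Lemma 1.2, every term contributes non-negatively on $A_N$.

**Lemma 2.1.** *Suppose that $p_{j-1}\in A_{N_j}$ and $p_j=R_{N_j}p_{j-1}$ for $1\le j\le8$. Then these eight steps strictly increase $H$ on every non-zero vector $\xi$ at $p_0$.*

*Proof.* The terms in (2.1) correspond to at least eight consecutive Farey edges. For an edge with traces $x,y$, put $u=d\log(y/x)(\xi)$, and call the edge *flat* if $(y/x)^2$ is real. If $H$ does not increase, then $u=0$ on each of our edges which is not flat.

Two consecutive edges are sides of one triangle, so $u$ cannot vanish on both. Nor can both be flat. For then the squares of the three traces would be real by (1.2), and the group would preserve a circle. But the ordinary set of a group in $A$ is empty or has infinitely many components. Thus flat and non-flat edges alternate.

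Consider a flat edge between two non-flat ones. By (1.1), on $\xi$ we have
$$d\log z+d\log z'=d\log x+d\log y+u\,\frac{y^2-x^2}{y^2+x^2}.$$
Each of $d\log z$, $d\log z'$ equals $d\log x$ or $d\log y$, and $u\ne0$. So the fraction is $0$ or $\pm1$. As no trace vanishes, $y^2=x^2$.

There are three successive flat edges of this kind. At the middle one choose signs so that $y=x$. Then $1/z+1/z'=1/2$ by (1.1). The next flat edge joins a vertex of trace $x(z'-1)$ to one of trace $x$ or $z'$. The first case gives $z'\in\{0,2\}$, which is impossible. Hence $1/z'=1\pm1/x$, and similarly $1/z=1\pm1/x$. Adding these, we find $x=\pm4/3$. This is the trace of an elliptic element, a contradiction. ∎

Next we deal with large partial quotients. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ if also $b\lesssim a$. The constants may depend on a given slice, but never on words or points.

**Lemma 2.2.** *Suppose that $N\to\infty$ and that $p$ and $R_Np$ converge to points of $\rho(\{\infty\}\times I')$ and $\rho(I\times\{0\})$ respectively. Let $\xi$ be a unit vector at $p$ whose limit has $H\ge0$. Then $|DR_N\xi|\to\infty$, and the direction of $DR_N\xi$ converges to one with $H>0$. The same holds with time reversed and $H$ replaced by $-H$. Moreover $J_N\asymp N^3$ on $A_N$.*

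*Proof.* Here $x^2\to4$, while $Y_0$ and $Y_N$ are bounded. For large $N$ we have $x^2\neq4$, since otherwise $Y_N$ would be unbounded. Write $x=2\cosh b$. The solution of (1.2) is
$$Y_n=\frac{\sinh(a+nb)}{i\sinh b},\qquad D_n:=Y_{n+1}-Y_{n-1}=-2i\cosh(a+nb).$$
Differentiating and eliminating $da$ and $db$, we obtain
$$\frac{dY_N}{D_N}=\frac{dY_0}{D_0}+G\,dx,\qquad G=\frac{N-x(Y_N/D_N-Y_0/D_0)}{x^2-4}.\tag{2.2}$$
Since $D_n^2=(x^2-4)Y_n^2-4$, both $D_0^2$ and $D_N^2$ tend to $-4$. By (1.2), this makes $(x,Y_0)$ and $(x,Y_N)$ local coordinates at the two limit points. Also $|G|\asymp N/|x^2-4|\to\infty$.

By (1.4), $dx(\xi)$ has a non-zero limit. So (2.2) shows that $|DR_N\xi|\to\infty$ and that its direction tends to $dx=0$. This direction has $H>0$ at the second limit point, by (1.4) and the case $N=0$ of (2.1). The reversed statement is proved in the same way.

Finally, on $A_N$ with $N$ large, Theorem 1.1 gives $|\ell|\asymp1/N$. Thus $|x^2-4|\asymp N^{-2}$ and $J_N\asymp|G|\asymp N^3$. ∎

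We need these facts for nearby characters too, which may not be discrete. An *$\eta$–chain* with word $\omega$ is a sequence $p_0,\dots,p_k$ with $p_j=R_{N_j}p_{j-1}$, where $p_{j-1}$ is within $\eta$ of $A_{N_j}$ and $p_j$ is within $\eta$ of $R_{N_j}A_{N_j}$. We denote the images of a vector $\xi_0\ne0$ along the chain by $\xi_j$.

**Proposition 2.3.** *For each sufficiently small $\varepsilon_0>0$ there are $\eta,\varepsilon>0$ and $\theta<1$ such that the following hold along every $\eta$–chain.*

(i) *If $H(\xi_0)\ge0$, then $H(\xi_j)\ge2\varepsilon_0|\xi_j|^2$ for $j\ge8$.*

(ii) *If $H(\xi_0)\ge\varepsilon_0|\xi_0|^2$, then $H(\xi_j)\ge\varepsilon|\xi_j|^2$ and $|\xi_i|\lesssim\theta^{j-i}|\xi_j|$ for $0\le i\le j$.*

*The same holds with time reversed and $H$ replaced by $-H$.*

*Proof.* Take a sequence of $\eta$–chains of a fixed length at most $15$, with $\eta\to0$, and unit vectors $\xi_0$ with $H(\xi_0)\ge0$. Pass to a subsequence along which all points and directions converge and each $N_j$ is constant or tends to infinity.

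A step with constant $N_j$ converges to an invertible map which does not decrease $H$. The other steps are described by Lemma 2.2. By induction, all limiting directions have $H\ge0$, and once $H$ is positive it remains so. Each ratio $|\xi_j|/|\xi_{j-1}|$ is bounded below.

If one of $N_1,\dots,N_8$ tends to infinity, then $H(\xi_8)\to\infty$ and the limiting direction at time $8$ has $H>0$. Otherwise Lemma 2.1 applies to the limit.

It follows that there is $c>0$ such that, for small $\eta$, the condition $H(\xi_0)\ge0$ implies
$$H(\xi_8)\ge H(\xi_0)+c|\xi_0|^2,\qquad H(\xi_j)\ge c|\xi_j|^2\quad(8\le j\le15),\qquad |\xi_j|\ge c|\xi_0|\quad(j\le8).$$
Induction gives (i) when $2\varepsilon_0\le c$.

If $H(\xi_0)\ge\varepsilon_0|\xi_0|^2$, the same limit argument gives the first assertion of (ii) for $j<8$, after decreasing $\eta$. Then $H(\xi_j)\asymp|\xi_j|^2$ for all $j$, and $H$ grows by a definite factor every eight steps. This proves (ii). The reversed statements have the same proof. ∎

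We call $\xi\ne0$ *unstable* if $H(\xi)\ge\varepsilon_0|\xi|^2$, and *stable* if $H(\xi)\le-\varepsilon_0|\xi|^2$. If $\xi_0$ is unstable and $\zeta_k$ is stable, then $|\det(\xi_j,\zeta_j)|\asymp|\xi_j||\zeta_j|$ for every $j$. The determinant has constant modulus, so along any $\eta$–chain
$$J_\omega(p_0)\asymp\frac{|\xi_k|}{|\xi_0|}\asymp\frac{|\zeta_0|}{|\zeta_k|}\gtrsim\theta^{-k}.\tag{2.3}$$
The same reasoning applies between any two times. Therefore
$$J_{\omega'\omega}(p_0)\asymp J_{\omega'}(p_0)\,J_\omega(R_{\omega'}p_0).\tag{2.4}$$

## 3 Distortion

In this section we show that, in any slice, the boundary arc corresponding to $I_\omega$ has size about $1/J(\omega)$, where
$$J(\omega)=J_\omega(\rho(t_\omega,0)).$$

For $0<r\le1$ put $U=\{\sigma:-1\le\operatorname{Re}\sigma\le0,\ 0\le\operatorname{Im}\sigma\le r\}$. For $N\ge1$ the map $\gamma_N$ sends $U$ into itself and does not increase Euclidean distances there. Call a slice *admissible* if $\sigma\in U$ and $H(f')\ge2\varepsilon_0|f'|^2>0$ along $\Phi(I)$.

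Using (1.4), we fix $\varepsilon_0$ so small that two things hold. First, the image of the Maskit slice under $\gamma_0$, which has $\sigma=0$, is admissible. Second, $H\le-2\varepsilon_0|\cdot|^2$ on the direction $dx=0$ along $\rho(\{\infty\}\times U)$, even when $r=1$.

We then take $\eta$ from Proposition 2.3. By uniform continuity of $\rho$, we may fix $r$ so small that $\rho(t,\sigma)$ begins an $\eta/2$–chain with word $\omega$ whenever $t\in I_\omega$ and $\sigma\in U$.

We write $\varphi$ for a local branch of $\log Y_0$.

**Lemma 3.1.** *Let $f$ map the disc $|z-z_0|<a$ holomorphically into $\mathcal X$, with $f'$ unstable and $a\le|f'|\le1/a$. Suppose that $f(z_0)$ begins an $\eta/2$–chain with word $\omega$, and put $J=J_\omega(f(z_0))$. There are $c,r_0>0$, depending only on $a$, such that on the disc $B=\{|z-z_0|<c/J\}$:*

(i) *the points $f(z)$ begin $\eta$–chains, and $J_\omega(f(z))\asymp|(\varphi R_\omega f)'(z)|\asymp|(R_\omega f)'(z)|\asymp J$;*

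(ii) *$\varphi R_\omega f$ is injective, and its image contains the disc of radius $r_0$ about $\varphi R_\omega f(z_0)$.*

*The same holds for stable curves with time reversed.*

*Proof.* Let $\psi$ be the inverse branch of $\varphi R_\omega f$ taking $\varphi R_\omega f(z_0)$ to $z_0$. Take the largest disc about that point on which $\psi$ is defined and all points $f\psi$ begin $\eta$–chains. Let its radius be $r'$.

By Proposition 2.3(ii), the tangent vector at time $k$ has norm comparable to its component $u_0$, which has modulus $1$. The tangent vectors at earlier times are therefore bounded, and so is $\psi'$. So at every time the curve stays within $Cr'$ of the central chain, and $|\psi-z_0|\le Cr'$.

If $Cr'<\min(\eta/2,a)$, then $\psi$ extends continuously to the closed disc. Its boundary values still give $\eta$–chains, so $\varphi R_\omega f$ has non-zero derivative at them. Then $\psi$ continues to a larger disc, contrary to maximality. Hence $r'$ is bounded below.

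The map $\psi$ is injective, and its derivative at the centre is comparable to $1/J$ by (2.3). Koebe's distortion theorem and (2.3) now give the result. ∎

**Proposition 3.2.** *For an admissible slice there is a point $\nu_*\in\mathbb H$ such that, with $\nu_\omega=\gamma_\omega^{-1}(\nu_*)$,*
$$\operatorname{diam}\bigl(\Phi(I_\omega)\cup\{\Phi(\nu_\omega)\}\bigr)\lesssim\frac1{J(\omega)},\qquad |\Phi'(\nu_\omega)|\operatorname{Im}\nu_\omega\asymp\frac1{J(\omega)}.\tag{3.1}$$
*Furthermore, for words $\omega,\omega'$ and single letters $N$,*
$$J(\omega'\omega)\asymp J(\omega')J(\omega),\qquad J(N)\asymp N^3.\tag{3.2}$$

*Proof.* For $t\in I_\omega$, apply Lemma 3.1 at $z_0=\Phi(t)$. The constant $a$ is uniform by compactness of $\Phi(I)$. Put $g(\nu)=\varphi(\rho(\nu,\gamma_\omega\sigma))$.

By uniform continuity of $\rho$, there is $r_1>0$ such that $|g(\nu)-g(\gamma_\omega t)|<r_0$ on the half-disc of spherical radius $r_1$ about $\gamma_\omega t$. On this half-disc
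$$\Phi\circ\gamma_\omega^{-1}=\psi\circ g,\tag{3.3}$$
since the set where equality holds is non-empty, open and closed.

A bounded number of these half-discs cover $I$. Hence $J_\omega(\rho(t,\sigma))\asymp J_\omega(\rho(t_\omega,\sigma))$ for $t\in I_\omega$, and the diameter of $\Phi(I_\omega)$ is at most a constant times the reciprocal of this number.

Now run the same argument backwards. At time $k$ use the stable curve $x^2=4$, which contains the points $\rho(\infty,\gamma_\omega\sigma')$, and let $\sigma'$ range over $U$. We obtain
$$J_\omega(\rho(t_\omega,\sigma'))\asymp J(\omega)\qquad(\sigma'\in U).\tag{3.4}$$
Together with (2.4), these comparisons for the Maskit slice give the first part of (3.2). The second part is in Lemma 2.2.

Fix $\nu_*\in\mathbb H$ inside the half-disc about $2$. By (3.3), it remains to check that $|g'(\nu_*)|\asymp1$. The upper bound is Cauchy's estimate. If the lower bound failed, a sequence of the univalent functions $g$ would converge to a constant, by Hurwitz's theorem. By Lemma 3.1(i), the derivative of $\rho(\cdot,\gamma_\omega\sigma)$ is bounded by a multiple of $|g'|$. So $\rho(\cdot,\sigma')$ would be constant on the half-disc for some $\sigma'\in U$. This contradicts Theorem 1.1. ∎

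**Lemma 3.3.** *Consider the Maskit slice or a Bers slice, and let $t$ be irrational. There are $g\in\mathrm{PGL}(2,\mathbb Z)$ for which the image of the slice under $g$ is admissible and $g^{-1}(I)$ is an arbitrarily short interval about $t$.*

*Proof.* For the Maskit slice, translate $t$ into $(0,1)$ and apply $\gamma_0$. Then apply $\gamma_\omega$, where $\omega$ is a long initial part of the resulting continued fraction, and use Proposition 2.3(i).

For a Bers slice, choose a Farey edge separating $\sigma$ from $t$ at which the cutting sequence turns. Using this edge we may normalise so that $t>1$ and $\operatorname{Re}\sigma<0$. We now follow the continued fraction of $t$. Two successive maps $\gamma_N$ contract the left half plane by a factor of at least $4$. So from some time on they carry a fixed neighbourhood of $\sigma$ into $U$.

At $\rho(t,\sigma)$ let $\xi=f_\sigma'$ and $\zeta=\partial\rho(t,\sigma)/\partial\bar\sigma$. Since holonomy is a local biholomorphism, $\det(\xi,\zeta)\ne0$. The images $\zeta_j$ are bounded by Cauchy's estimate, because $\rho(I\times U)$ is compact. Hence $|\xi_j|$ is bounded below.

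If $H(\xi_j)\le0$ for all large $j$, the reversed form of Proposition 2.3 would give $\xi_j\to0$. Thus $H(\xi_j)>0$ for some large $j$. This inequality persists at the boundary points corresponding to a small interval about $t$. Proposition 2.3(i) completes the proof. ∎

## 4 The Maskit and Bers boundaries

We can now compute the dimension.

**Theorem 4.1.** *There is a number $\delta$ with $1<\delta<2$ such that every arc in the boundary of the Maskit slice, or of any Bers slice, has Hausdorff dimension $\delta$. It is the exponent of convergence of the series (0.1).*

We first define $\delta$ and then prove two lemmas. Put
$$Z_k(s)=\sum_{\omega\text{ of length }k}J(\omega)^{-s}.$$
By (3.2), this sum is finite exactly when $s>1/3$. In that range $Z_{k+l}\asymp Z_kZ_l$, with constants uniform for bounded $s$. Hence
$$Z_k(s)\asymp e^{kP(s)}$$
for a convex function $P$, which tends to $+\infty$ as $s\downarrow1/3$. By (2.3), $P$ decreases strictly to $-\infty$.

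Let $\delta$ be the zero of $P$. Then $Z_k(\delta)\asymp1$, and $\sum_\omega J(\omega)^{-s}$ converges exactly when $s>\delta$.

**Lemma 4.2.** *We have $\delta<2$. For an admissible slice, $\Phi(I)$ has Hausdorff dimension $\delta$ and finite $\delta$–dimensional measure.*

*Proof.* Distinct words give distinct elements of $\mathrm{PGL}(2,\mathbb Z)$. So the unit hyperbolic discs about the points $\nu_\omega$ have bounded overlap. By Koebe's theorem and (3.1), the image of such a disc contains a Euclidean disc $E_\omega$ centred at $\Phi(\nu_\omega)$, with radius comparable to $1/J(\omega)$. The $E_\omega$ have bounded overlap and lie in a bounded set. Summing their areas gives $\sum J(\omega)^{-2}<\infty$, so $\delta<2$.

The arcs $\Phi(I_\omega)$, with $\omega$ of length $k$, cover all but one point of $\Phi(I)$. By (3.1) and $Z_k(\delta)\asymp1$, the $\delta$–dimensional measure is finite.

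For the lower bound let $1/3<s<\delta$. Choose $C_1\ge1$ with $J(\omega'\omega)\le C_1J(\omega')J(\omega)$. Since $Z_k(s)\to\infty$, there is a finite set $\mathcal W$ of words of equal length with
$$\sum_{\omega\in\mathcal W}(C_1J(\omega))^{-s}\ge1.$$
Choose probability weights on $\mathcal W$ no larger than these terms. Push the product measure on $\mathcal W^{\mathbb N}$ forward to $\Phi(I)$, using continued fractions. The sequences beginning with a given concatenation $\omega$ have mass at most $J(\omega)^{-s}$.

Given a disc of small radius $r$, stop each sequence at the first concatenation with $J(\omega)\ge1/r$. As $\mathcal W$ is finite, $J(\omega)\asymp1/r$. If $\Phi(I_\omega)$ meets the disc, then $E_\omega$ has radius comparable to $r$ and lies within $Cr$ of it. By area, only boundedly many such words occur. So the disc has mass $O(r^s)$, and the dimension is at least $s$. ∎

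**Lemma 4.3.** *If $t$ is irrational with unbounded partial quotients, then $\Phi'$ has no finite non-zero non-tangential limit at $t$.*

*Proof.* By Lemma 3.3 we may assume that the slice is admissible and $t\in I$. Let $\omega_k$ consist of the first $k$ partial quotients of $t$, and let $q_k$ be the denominator of $t_{\omega_k}$. Then
$$\operatorname{Im}\nu_{\omega_k}\asymp q_k^{-2},\qquad |\nu_{\omega_k}-t|\lesssim q_k^{-2},\qquad q_{k+1}/q_k\asymp N_{k+1}.$$
So $\nu_{\omega_k}\to t$ non-tangentially. By (3.1) and (3.2),
$$\frac{|\Phi'(\nu_{\omega_{k+1}})|}{|\Phi'(\nu_{\omega_k})|}\asymp N_{k+1}^{-3}\,N_{k+1}^{2}=\frac1{N_{k+1}}.$$
This ratio cannot tend to $1$. ∎

*Proof of Theorem 4.1.* By Lemma 3.3, every boundary arc contains an admissible one, and countably many admissible arcs cover all but countably many boundary points. So Lemma 4.2 gives dimension $\delta$ for every arc. In particular $\delta\ge1$.

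Suppose that $\delta=1$. By Lemma 4.2, one period of $\partial\mathcal M$ has finite length. Then $e^{i\pi\Phi}$, as a function of $e^{2\pi i\nu}$, maps the unit disc conformally onto a domain bounded by a rectifiable Jordan curve. By the theorem of F. and M. Riesz [21, Chapter 6], $\Phi'$ has a finite non-zero non-tangential limit almost everywhere. But almost every real number has unbounded partial quotients. This contradicts Lemma 4.3, so $\delta>1$.

Finally, for $0<p/q\le1$ we have $\gamma_0(p/q)=t_\omega$ for one or two words $\omega$, and every word occurs. Up to sign and conjugation, $T'_{p/q}(\mu_{p/q})$ is the value of $dx$ on the image of $f'$ under $R_\omega R_0$. This vector is based in $\rho(\{\infty\}\times I')$ and has $H>0$, whereas $H$ is uniformly negative there on the direction $dx=0$. By (2.3),
$$|T'_{p/q}(\mu_{p/q})|\asymp J(\omega).$$
Thus (0.1) converges exactly when $s>\delta$. ∎

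**Theorem 4.4.** *For the Maskit slice and every Bers slice, and for almost every $t\in\mathbb R$, the function $\arg(\Phi(\nu)-\Phi(t))$ is unbounded above and below along every curve in $\mathbb H$ ending at $t$.*

*Proof.* McMillan's twist theorem [21, Chapter 6] says that, at almost every boundary point, a conformal map either behaves in this way or has a finite non-zero angular derivative. Lemma 4.3 excludes the second possibility almost everywhere. ∎

## 5 $\lambda$–slices and the whole boundary

In this section we transfer Theorem 4.1 to the remaining sets. We use the local coordinates $(\bar\sigma,z)$ of Section 1. The graphs $z=\Phi_\sigma(\nu)$, one for each $\nu\in\overline{\mathbb H}$, are disjoint and locally uniformly Lipschitz. We call them *leaves*.

Let $h(\sigma)=\Phi_\sigma(\nu)-\Phi_\sigma(\nu')$ be the difference of two leaves. It is bounded and has no zeros near a given $\sigma_0$. As in the $\lambda$–lemma [14], we apply Harnack's inequality to $\log(M/|h|)$, where $M$ is a bound for $|h|$. For each $\alpha<1$ we obtain a disc $D$ about $\sigma_0$ such that
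$$|h(\sigma)|\lesssim|h(\sigma')|^\alpha,\qquad |h'|\lesssim|h|\bigl(1+\bigl|\log|h|\bigr|\bigr)\qquad(\sigma,\sigma'\in D),\tag{5.1}$$
uniformly in $\nu$ and $\nu'$.

For $\lambda>0$, the slice $\mathcal Q_\lambda$ lies in the smooth curve $\mathcal C=\{\operatorname{tr}S=2\cosh\lambda\}$, parametrised by the complex twist $\tau$. It is the component of the quasi-Fuchsian parameters which contains the real axis.

**Theorem 5.1.** *For every $\lambda>0$, every non-empty open subset of $\partial\mathcal Q_\lambda$ has Hausdorff dimension $\delta$.*

*Proof.* By [20, Theorem 4.2], for non-real $\tau\in\mathcal Q_\lambda$ one boundary component of the convex core is bent along $S$ with complex shear $\pm\tau$. Its hyperbolic structure is determined by $\lambda$ and $\operatorname{Re}\tau$. By Sullivan's theorem [5], the corresponding conformal structure is a bounded distance from it.

Fix a boundary point $p$. After interchanging the ends if necessary, $\sigma$ remains in a compact subset of $\mathbb H$ as we approach $p$ within $\mathcal Q_\lambda$. By Theorem 1.1, $p=\rho(t_0,\sigma_0)$ with $t_0\in\widehat{\mathbb R}$ and $\sigma_0\in\mathbb H$, and $(\nu,\sigma)\to(t_0,\sigma_0)$ along any such approach.

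Suppose that $\mathcal C$ is transverse at $p$ to the leaf of $t_0$. Each nearby leaf then meets $\mathcal C$ near $p$ in one point $p(\nu)$, and $|p(\nu)-p(\nu')|\asymp|h|$, with $h$ evaluated at $p(\nu)$. The image of a small open half-disc at $t_0$ is connected and meets $\mathcal Q_\lambda$, so it lies in $\mathcal Q_\lambda$. Thus, near $p$, the boundary is the image of an interval.

By (5.1), this boundary piece is related to an arc of the Bers boundary $\Phi_{\sigma_0}(\widehat{\mathbb R})$ by a bijection which is $\alpha$–Hölder in both directions. Its dimension therefore lies between $\alpha\delta$ and $\delta/\alpha$. By shrinking the neighbourhood we may take $\alpha$ as close to $1$ as we please.

It remains to see that tangencies do not matter; compare [2]. The curve $\mathcal C$ is not contained in the leaf of $t_0$, since it has quasi-Fuchsian points near $p$. At a tangency it is therefore a graph $z=\Phi_\sigma(t_0)+e(\sigma)$, where $e$ has a zero of finite order at $\sigma_0$. A tangency with another leaf requires $h=e$ and $h'=e'$, where $h$ is the difference of the two leaves. But $|e'/e|\asymp|\sigma-\sigma_0|^{-1}$, so (5.1) rules this out near $\sigma_0$. Hence tangencies are isolated.

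The boundary itself has no isolated points. At such a point the holomorphic function $\nu$, with values in $\mathbb H$, would extend with a value in $\mathbb H$. So transverse points are dense in the boundary, and the other points are countable. Letting $\alpha\to1$ and using countable stability of dimension gives the result. ∎

**Theorem 5.2.** *Every non-empty open subset of $\partial\mathcal Q$ has Hausdorff dimension $2+\delta$.*

*Proof.* First consider the points $\rho(t,\sigma)$ with $t\in\widehat{\mathbb R}$ and $\sigma\in\mathbb H$. Together with their complex conjugates, they are dense in $\partial\mathcal Q$. By (5.1), the map
$$(\sigma,\Phi_{\sigma_0}(t))\longmapsto(\sigma,\Phi_\sigma(t))$$
is $\alpha$–Hölder in both directions for $\sigma\in D$. The product of a disc and a set of dimension $\delta$ has dimension $2+\delta$ [6, Chapter 7]. Letting $\alpha\to1$, we see that every open piece of this set of points has dimension $2+\delta$.

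It remains to bound the dimension of the set where both invariants lie in $\widehat{\mathbb R}$. If one of them is rational, the point lies on one of countably many complex curves. Otherwise a change of marking carries it into $A$. So it suffices to show that $\dim_H A\le2+\delta$.

Let $\omega$ be a long word and let $\sigma=\gamma_{\omega'}(0)$. In the Maskit slice with bottom invariant $0$, the arc $\Phi(I_{\omega'\omega})$ has diameter $\lesssim1/(J(\omega')J(\omega))$. It therefore lies in a disc $B$ of Lemma 3.1 for the word $\omega'$, on which $R_{\omega'}f$ has derivative comparable to $J(\omega')$. Hence
$$\operatorname{diam}\rho(I_\omega\times\{\sigma\})\lesssim1/J(\omega).$$
Such points $\sigma$ are dense in $I'$, so this holds for all $\sigma\in I'$.

As in the proof of (3.4), the set $\rho(\{t_\omega\}\times I')$ lies on boundedly many graphs of bounded slope over discs of radius $r_0$. Thus $\rho(I_\omega\times I')$ can be covered by $O(J(\omega)^2)$ balls of radius $1/J(\omega)$. Summing over the words of length $k$, the $(2+\delta)$–th powers of these radii add up to $O(Z_k(\delta))=O(1)$. The remaining set $\rho(\{\infty\}\times I')$ lies on a complex curve. Letting $k\to\infty$ completes the proof. ∎

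**Remarks 5.3.** (a) The inequality $\delta>1$ comes from a mismatch of exponents. A partial quotient $N$ shrinks an interval of slopes by $N^{-2}$, but it shrinks the corresponding boundary arc by $N^{-3}$.

(b) We have not computed $\delta$ numerically. Our proof of hyperbolicity relies on the layered triangulations of punctured torus bundles, and it does not cover Teichmüller spaces of higher dimension.
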